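# Large-time behaviour of clouds with finite mass for Smoluchowski's coagulation equation with diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a cloud of clusters which coagulate and diffuse in the whole space, with a diffusivity that depends on the cluster size. In dimensions one and two we find the sharp growth law of the typical size. In the plane we prove the scaling hypothesis, for data of any size, for a family of coefficients which contains the Brownian kernel with Stokes–Einstein diffusivities. The limit is Gaussian in space, and its size distribution depends neither on the data nor on the diffusivities. On the line we construct solutions which are self-similar in both space and size.

## 1 Introduction

Consider particles which perform Brownian motions and stick together when they meet. Let $f_k(t,x)$ be the concentration of clusters of size $k\in\mathbb N$ at time $t$ and position $x\in\mathbb R^n$. In Smoluchowski's theory [Smo16] these functions solve

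$$\partial_tf_k=D_k\Delta f_k+Q_k,\qquad Q_k=\frac12\sum_{j=1}^{k-1}K(j,k-j)f_jf_{k-j}-f_k\sum_{j\ge1}K(j,k)f_j. \tag{1.1}$$

We are interested in a localised cloud of finite mass. Diffusion dilutes such a cloud and slows down coagulation, while coagulation produces heavy clusters and slows down diffusion. The cases $n=2$ and $n=1$ also describe three-dimensional clouds released along a line or a plane.

### 1.1 Assumptions on the coefficients

Throughout, $n\in\{1,2\}$. We use Smoluchowski's rate for clusters of radius $k^\alpha$,

$$K(j,k)=c_*(D_j+D_k)(j^\alpha+k^\alpha),\qquad c_*>0,\quad \alpha\in[0,1). \tag{1.2}$$

For some $\beta\ge0$ we require

$$1=D_1\ge D_2\ge\dots>0,\qquad k^\beta D_k\ \text{non-decreasing},\qquad D_k=k^{-\beta}\ \text{ if } n=1. \tag{1.3}$$

**Remark 1.1.** The choice $\alpha=1/3$, $D_k=k^{-1/3}$ gives the Brownian kernel with the Stokes–Einstein law. The case $\alpha=0$ is the diffusion-controlled limit of the rate derived for planar particles in [HR06].

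### 1.2 The scaling hypothesis

The scaling hypothesis predicts that a coagulating system approaches a universal profile when it is viewed on its own growing scales. For the spatially homogeneous equation, this was proved for the solvable kernels in [MP04] and for perturbations of the constant kernel in [CT21]. Profiles for many other kernels were constructed in [FL05, EMR05].

Work on (1.1) has concentrated on existence, uniqueness, moment bounds and conservation of mass [LM02, Nor04, HR07]. If $K$ and $D_k$ are constant, the generating function of $f$ solves a scalar equation of the form $u_t=\Delta u-u^2$. The logarithmic asymptotics of this equation in the plane [GV84] and its solutions with Dirac data on the line [BF83] then describe the cloud.

This reduction fails as soon as $D_k$ depends on $k$. To our knowledge, the growth law, the existence of self-similar clouds and convergence to a scaling form have all been open in that case.

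### 1.3 The expected scales

Let $G_\theta(x)=(4\pi\theta)^{-n/2}e^{-|x|^2/(4\theta)}$, and put

$$N_k(t)=\int f_k(t,x)\,dx,\qquad M_p(t)=\sum_kk^pN_k(t).$$

If clusters of size $k$ fill a region of diameter $(D_kt)^{1/2}$, then the numbers $N_k$ coagulate with an effective homogeneity $\lambda$ and on a time scale $\tau$ given by

$$\lambda=\alpha-\frac\beta2,\quad\tau=\sqrt t\quad(n=1),\qquad\qquad \lambda=\alpha,\quad\tau=\frac{c_*}{4\pi}\log t\quad(n=2).$$

One therefore expects the typical size

$$\sigma(t)=\tau(t)^{1/(1-\lambda)}.$$

In the plane, sizes change so slowly that $f_k$ should be close to $N_kG_{D_kt}$. The diffusivities then cancel from the collision rate, because

$$4\pi t\,(D_j+D_k)\int_{\mathbb R^2}G_{D_jt}G_{D_kt}\,dx=1. \tag{1.4}$$

On the line, coagulation and diffusion remain of the same order.

### 1.4 Main results

**Definition 1.2.** A solution is a non-trivial family of non-negative functions $f_k\in C([0,\infty);L^1(\mathbb R^n))$ such that

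- $f_k\sum_jK(j,k)f_j\in L^1((0,T)\times\mathbb R^n)$ for all $k$ and $T$;
- (1.1) holds in the sense of Duhamel's formula;
- $\sum_kk\int(1+|x|^2)f_k(0,x)\,dx<\infty$.

By Lemma 2.3 below, $M_1$ is a positive constant for $t>0$. Dividing $f$ by this constant only changes $c_*$, so we assume $M_1=1$ for $t>0$.

**Remark 1.3.** The results hold for every solution, and uniqueness for (1.1) is not used. If $\sum_kkf_k(0,\cdot)$ is also bounded, a solution is obtained by the usual truncation to finitely many sizes. The proof of Lemma 2.2 supplies the uniform $L^\infty$ bounds.

The first statement confirms the growth law.

**Proposition 1.4.** *Assume (1.2) and (1.3). For each solution and each $p\in(\lambda,1)$ there are $c,C>0$ such that*

$$c\,\sigma(t)^{p-1}\le M_p(t)\le C\sigma(t)^{p-1}\qquad\text{for }t\ge2.$$

*Moreover, the probability measures $\mu_t=\sum_kkN_k(t)\delta_{k/\sigma(t)}$ are tight in $(0,\infty)$ as $t\to\infty$.*

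Our main result is the scaling hypothesis in the plane.

**Theorem 1.5.** *Let $n=2$ and $\alpha\in[0,1/2]$, and assume (1.2) and (1.3). There is a probability measure $\mu_*$ on $(0,\infty)$, depending only on $\alpha$, such that for each solution and each bounded continuous $\chi$,*

$$\int\chi\,d\mu_t\longrightarrow\int\chi\,d\mu_*,\qquad \Big\|\sum_kk\,\chi\Big(\frac k{\sigma(t)}\Big)\big(f_k(t)-N_k(t)G_{D_kt}\big)\Big\|_{L^1}\longrightarrow0 \tag{1.5}$$

*as $t\to\infty$. The measure $y^{-1}\mu_*(dy)$ is a self-similar profile of the homogeneous equation with kernel $y^\alpha+z^\alpha$. For $\alpha=0$ it is $e^{-y}dy$.*

*In particular, if $D_k=k^{-\beta}$ and $L(t)^2=t\sigma(t)^{-\beta}$, then*

$$L^2\sum_kk\,\chi(k/\sigma)f_k(t,L\,\cdot)\longrightarrow\int\chi(y)\,G_{y^{-\beta}}\,\mu_*(dy)\qquad\text{in }L^1(\mathbb R^2). \tag{1.6}$$

**Remark 1.6.** For the Brownian kernel the typical size thus grows like $(\log t)^{3/2}$, and the radius of the cloud like $t^{1/2}(\log t)^{-1/4}$. The limiting size distribution belongs to the kernel $y^{1/3}+z^{1/3}$.

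To state the result on the line, we extend $D(m)=m^{-\beta}$ and $K$ to all positive sizes. We put $a=\frac1{2(1-\lambda)}$ and $\ell=a(1-\alpha)$, so that $\ell+a\beta/2=1/2$.

**Theorem 1.7.** *Let $n=1$, $\alpha\in[0,1)$ and $\beta>0$. There is a probability measure $\nu=\nu_x(dm)\,dx$ on $\mathbb R\times(0,\infty)$ such that $\int D\,d\nu_x$ is bounded in $x$ and*

$$\int\big(D\psi_{xx}-\ell x\psi_x-am\psi_m\big)d\nu+\iiint\frac{K(m,m')}{m'}\big[\psi(x,m+m')-\psi(x,m)\big]\nu_x(dm)\nu_x(dm')\,dx=0 \tag{1.7}$$

*for all $\psi\in C_c^2(\mathbb R\times(0,\infty))$.*

Equation (1.7) says that the image of $\nu$ under $(x,m)\mapsto(t^\ell x,t^am)$ is the mass distribution of a weak solution to (1.1) with continuous sizes.

**Remark 1.8.** We do not prove convergence to a profile on the line, or in the plane for $\alpha>1/2$. The restriction $\alpha\le1/2$ enters only in Lemma 4.3.

### 1.5 Outline of the article

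Section 2 collects estimates which follow from the fact that mass moves only to larger and slower clusters. Section 3 contains the proof of Proposition 1.4. In Section 4 we justify the use of (1.4) and identify the limit. Theorem 1.7 is proved in Section 5.

The constants $c,C$ may depend on the solution and on fixed parameters, but not on time.

## 2 Pointwise bounds and spatial moments

For a finitely supported sequence $\varphi$ we have

$$\sum_k\varphi_kQ_k=\frac12\sum_{j,k}K(j,k)(\varphi_{j+k}-\varphi_j-\varphi_k)f_jf_k. \tag{2.1}$$

**Lemma 2.1.** *Let each $\Psi_k\ge0$ be smooth on $[s,t]\times\mathbb R^n$ and bounded together with its derivatives. Suppose that $\Psi_k$ is non-increasing in $k$ and that $(\partial_r+D_k\Delta)\Psi_k(r,x)\le b_k(r)$ with $b_k\ge0$. Then*

$$\sum_kk\int\Psi_kf_k(t)\,dx\le\sum_kk\int\Psi_kf_k(s)\,dx+\int_s^t\sum_kkb_kN_k\,dr.$$

*Proof.* We test (1.1) with $\varphi_k=k\Psi_k\mathbf 1_{k\le J}$. Since $\varphi_k/k$ is non-increasing, $\varphi$ is subadditive and (2.1) is non-positive. Now let $J\to\infty$. ∎

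In particular, $M_1$ does not increase. The Gaussian comparison in the next lemma is due to Norris [Nor04] and to Hammond and Rezakhanlou [HR07].

**Lemma 2.2.** *Let $\psi_k\ge0$ be non-increasing and let $s<t$. Then*

$$\Big\|\sum_kk\psi_kD_k^{n/2}f_k(t)\Big\|_{L^\infty}\le(4\pi(t-s))^{-n/2}\sum_kk\psi_kN_k(s).$$

*Proof.* Fix $x_0$ and $\delta>0$. The functions

$$\Psi_k(r,x)=\psi_kD_k^{n/2}G_{D_k(t+\delta-r)}(x-x_0)=\frac{\psi_k}{(4\pi(t+\delta-r))^{n/2}}\exp\Big(-\frac{|x-x_0|^2}{4D_k(t+\delta-r)}\Big)$$

satisfy the assumptions of Lemma 2.1 with $b_k=0$. Letting $\delta\to0$ gives the bound for almost every $x_0$. ∎

For $j\le k$ we have $K(j,k)\le4c_*D_jk^\alpha$. Since $D_j\le D_j^{n/2}$, Lemma 2.2 yields, for $t,R>0$,

$$\int\sum_{j\le k,\ k\ge R}jK(j,k)f_jf_k\,dx\le Ct^{-n/2}R^{\alpha-1}. \tag{2.2}$$

**Lemma 2.3.** *Let $(\varphi_k)_{k\ge0}$ be Lipschitz with $\varphi_0=0$. Then $\sum_k\varphi_kN_k$ is locally absolutely continuous for $t>0$, and its derivative is the integral over $x$ of the right-hand side of (2.1). In particular, $M_1$ is constant for $t>0$.*

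*Proof.* We approximate $\varphi$ pointwise by finitely supported sequences with a common Lipschitz constant. These satisfy $|\varphi_{j+k}-\varphi_j-\varphi_k|\le C\min\{j,k\}$. Dominated convergence applies by (2.2) with $R=1$. ∎

**Lemma 2.4.** *We have $\sum_kk\int|x|^2f_k(t)\,dx\le C(1+t)$. If $\gamma\in(0,2]$ and $\beta\gamma\le2(1-p)$, then also*

$$V(t):=\sum_kk^p\int\Big(\frac{|x|^2}{D_k}\Big)^{\gamma/2}f_k(t)\,dx\le C+C\int_0^t(1+r)^{\gamma/2-1}M_p(r)\,dr.$$

*Proof.* Let $h(z)=z^{\gamma/2}/(1+\delta z^{\gamma/2})$ and $\Psi_k=k^{p-1}h(1+r+|x|^2/D_k)$. Since $h(z)z^{-\gamma/2}$ is non-increasing, (1.3) gives

$$\Psi_{k+1}/\Psi_k\le(1+1/k)^{p-1+\beta\gamma/2}\le1.$$

Since $h$ is concave,

$$(\partial_r+D_k\Delta)\Psi_k\le(1+2n)k^{p-1}(1+r)^{\gamma/2-1}.$$

Moreover, $\Psi_k(0,x)\le1+|x|^2$. The second claim follows from Lemma 2.1 as $\delta\to0$. For the first we take $\gamma=2$ and $\Psi_k=h(|x|^2)$. ∎

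## 3 Growth of the typical size

In this section we prove Proposition 1.4. Fix $p\in(\lambda,1)$ and put

$$\kappa=\frac{1-p}{1-\lambda}\in(0,1).$$

### 3.1 The upper bound

We retain only collisions of clusters with comparable sizes. This is close in spirit to the moment estimates for the homogeneous equation in [EMP02].

We use the following consequence of the Cauchy–Schwarz inequality and $p>\lambda$. If $M>0$, $R^{p-1}=M/4$ and $n_i\ge0$ for $i\in\mathbb Z$, then

$$\sum_{2^i\le R}2^{ip}n_i\ge cM\quad\Longrightarrow\quad\sum_{2^i\le R}2^{i(p+\lambda)}n_i^2\ge c'M^2R^{\lambda-p}=c''M^{1+1/\kappa}. \tag{3.1}$$

Choose $\gamma$ as in Lemma 2.4, with $\gamma>\kappa$ if $n=1$. This is possible because for $n=1$ the inequality $\beta\kappa<2(1-p)$ is equivalent to $\alpha<1$. Let $Y(T)=\max_{[2,T]}\tau^\kappa M_p$. Since $Y(T)\ge Y(2)>0$, Lemma 2.4 gives

$$V(t)\le CY(T)\,t^{\gamma/2}\tau(t)^{-\kappa}\qquad\text{for }2\le t\le T. \tag{3.2}$$

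It suffices to bound $Y(T)$ for those large $T$ at which $Y(T)=\tau(T)^\kappa M_p(T)$. Write $M=M_p(T)$ and define $T'$ by $\tau(T')=\tau(T)/2$.

Let $t\in[T',T]$. Then $M_p(t)\ge M$ by monotonicity, and $V(t)\le Ct^{\gamma/2}M$ by (3.2). By Chebyshev's inequality there is $\Lambda$, independent of $T$, such that the regions $|x|^2>\Lambda D_kt$ contribute at most $M/2$ to $M_p(t)$. The sizes $k>R$ contribute at most $R^{p-1}=M/4$. Hence

$$n_i=\sum_{2^i\le k<2^{i+1}}\int_{|x|^2\le\Lambda D_kt}f_k(t)\,dx$$

satisfies the hypothesis of (3.1).

For $j,k\in[2^i,2^{i+1})$ we have

$$K(j,k)\big(j^p+k^p-(j+k)^p\big)\ge cD_{2^i}2^{i(\alpha+p)}.$$

The ball $|x|^2\le\Lambda D_{2^i}t$ has volume $C(D_{2^i}t)^{n/2}$. Lemma 2.3 and the Cauchy–Schwarz inequality in $x$ thus give

$$-M_p'(t)\ge ct^{-n/2}\sum_i2^{i(p+\lambda)}n_i^2\ge c\,\tau'(t)M^{1+1/\kappa}.$$

We integrate over $[T',T]$ and use $M_p(T')\le2^\kappa M$. This gives $\tau(T)M^{1/\kappa}\le C$, that is, $Y(T)\le C$. Since $\tau^{-\kappa}=\sigma^{p-1}$, the upper bound follows. It also gives the tightness of $\mu_t$ at zero.

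### 3.2 The lower bound

As in [MP04], we use the desingularised Laplace transform

$$\Phi(t,q)=\sum_k(1-e^{-qk})N_k(t).$$

By Lemma 2.3,

$$-\partial_t\Phi=\frac12\int\sum_{j,k}K(j,k)(1-e^{-qj})(1-e^{-qk})f_jf_k\,dx\le Cq^{2-\alpha}\Big\|\sum_jjD_jf_j\Big\|_{L^\infty}. \tag{3.3}$$

Here we ordered $j\le k$ and used $1-e^{-qj}\le qj$ and $k^\alpha(1-e^{-qk})\le q^{1-\alpha}k$.

If $n=2$, the last norm is at most $C/t$ by Lemma 2.2. If $n=1$, we take $\psi_k=D_k^{1/2}$ in that lemma. Since $1-\beta/2>\lambda$, the norm is then bounded for $t\ge4$ by

$$Ct^{-1/2}M_{1-\beta/2}(t/2)\le Ct^{-1/2}\sigma^{-\beta/2}=Ct^{\ell-1}.$$

In both cases, integration gives

$$0\le1-\frac{\Phi(t,q)}q\le1-\frac{\Phi(4,q)}q+C\big(q\sigma(t)\big)^{1-\alpha}. \tag{3.4}$$

The quantity $1-\Phi(4,q)/q$ vanishes as $q\to0$, and $1-\Phi(t,q)/q\ge\frac12\sum_{k\ge2/q}kN_k(t)$. Taking $q=2/(R\sigma)$, we find

$$\limsup_{t\to\infty}\mu_t([R,\infty))\le CR^{\alpha-1}.$$

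This is tightness at infinity. For a large fixed $R$ it also gives $M_p\ge\frac12(R\sigma)^{p-1}$ for large $t$. Since $M_p$ is positive and non-increasing, Proposition 1.4 is proved. ∎

## 4 Asymptotic behaviour in the plane

In this section $n=2$, and $\sigma$ stands for $\sigma(t)$.

### 4.1 The Gaussian shape

A typical cluster may absorb many small ones during the time in which it spreads. We therefore compare $f_k$ with a Gaussian only after averaging over $k$.

**Lemma 4.1.** *Fix $A>1$. Consider sequences $w$ which vanish outside $[\sigma/A,A\sigma]$ and satisfy $|w_k|\le A$ and $|w_j-w_k|\le A|j-k|/\sigma$. Uniformly in such $w$,*

$$\Big\|\sum_kkw_k\big(f_k(t)-N_k(t)G_{D_kt}\big)\Big\|_{L^1}\longrightarrow0\qquad\text{as }t\to\infty.$$

*Proof.* For $\theta>0$ put $E_k^\theta=kw_kG_{D_k\theta}$ and $E_0^\theta=0$. We have $\|G_b-G_{b'}\|_{L^1}\le C|\log(b/b')|$ and $0\le\log(D_k/D_{k+1})\le\beta/k$. Hence $k\mapsto E_k^\theta$ is Lipschitz with values in $L^1$, uniformly in $\theta$, $t$ and $w$. It follows that

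$$\|E_{j+k}^\theta-E_j^\theta-E_k^\theta\|_{L^1}\le C\min\{j,k\}\,\mathbf 1_{\max\{j,k\}\ge\sigma/(2A)}.$$

The rearrangement (2.1) and the bound (2.2) now give, for $r>0$,

$$\Big\|\sum_kE_k^\theta*Q_k(r)\Big\|_{L^1}+\Big\|\sum_kE_k^\theta\int Q_k(r)\,dx\Big\|_{L^1}\le\frac{C\sigma^{\alpha-1}}r. \tag{4.1}$$

Let $s=t\sigma^{-\beta-1}$, which lies in $[1,t/2]$ for large $t$. We apply Duhamel's formula on $[s,t]$ and use the first part of (4.1) with $\theta=t-r$. We also integrate $N_k'=\int Q_k\,dx$ over $[s,t]$ and use the second part with $\theta=t$. The norm in the lemma is then at most

$$C\sigma^{\alpha-1}\log\sigma+\sum_kk|w_k|\,\big\|G_{D_k(t-s)}*f_k(s)-N_k(s)G_{D_kt}\big\|_{L^1}.$$

On the support of $w$ we have $D_k\ge c\sigma^{-\beta}$. Moreover, $\|G_b(\cdot-y)-G_b\|_{L^1}\le C|y|b^{-1/2}$. By Lemma 2.4, the last sum is therefore bounded by

$$C\frac st+C\Big(\frac{\sigma^\beta}t\Big)^{1/2}\sum_kk\int|y|f_k(s,y)\,dy\le C\sigma^{-1/2}.$$

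Since $\sigma\to\infty$ and $\alpha<1$, the claim follows. ∎

### 4.2 The collision term

We define a measure on $(0,\infty)^2$ by

$$\Pi_t=\sum_{j,k}\Big(4\pi t(D_j+D_k)\,jk\int f_jf_k\,dx\Big)\delta_{(j/\sigma,\,k/\sigma)}.$$

**Lemma 4.2.** *The measures $\Pi_t$ are bounded and tight as $t\to\infty$. For each bounded continuous $B$,*

$$\int B\,d\Pi_t-\int B\,d(\mu_t\otimes\mu_t)\longrightarrow0.$$

*Proof.* By symmetry we may estimate $\Pi_t$ on $j\le k$, where $D_j+D_k\le2D_j$. We apply Lemma 2.2 with $s=t/2$, once with $\psi=1$ and once with $\psi_j=\mathbf 1_{j<\eta\sigma}$. This shows that the total mass is bounded and that

$$\Pi_t\big(\max\{y,z\}>\eta^{-1}\big)\le C\mu_t\big((\eta^{-1},\infty)\big),\qquad\Pi_t\big(\min\{y,z\}<\eta\big)\le C\sum_{j<\eta\sigma}jN_j(t/2).$$

Tightness follows from Proposition 1.4, since $\sigma(t/2)\sim\sigma(t)$. By density, it remains to treat $B=\chi_1\otimes\chi_2$ with $\chi_1,\chi_2\in C_c^1(0,\infty)$.

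Put $D_*=D_{\lceil\sigma\rceil}$ and

$$U_1=\sum_jj\chi_1(j/\sigma)\frac{D_j}{D_*}f_j,\qquad U_2=\sum_kk\chi_2(k/\sigma)f_k.$$

Let $\bar U_1,\bar U_2$ be the same sums with $f_k$ replaced by $N_kG_{D_kt}$. By (1.3), both sequences of weights are admissible in Lemma 4.1, so $\|U_i-\bar U_i\|_{L^1}\to0$. By Lemma 2.2 and the formula for $G$, all four functions are bounded by $C/(D_*t)$. Thus

$$D_*t\int(U_1U_2-\bar U_1\bar U_2)\,dx\longrightarrow0.$$

We add the corresponding statement with the factor $D_k/D_*$ placed in the second sum. The claim then follows from (1.4). ∎

### 4.3 The limit equation

For a family $(\rho_u)_{u>0}$ of probability measures on $(0,\infty)$, define

$$F(u,q)=\int\frac{1-e^{-qy}}y\rho_u(dy),\qquad P(u,q)=\int y^{\alpha-1}(1-e^{-qy})\rho_u(dy).$$

We call the family *admissible* if it is weakly continuous, if $\int y^{-\delta}d\rho_u$ is locally bounded in $u>0$ for some $\delta\in(0,1)$, and if, for some $C$,

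$$\partial_uF=-FP,\qquad0\le q-F(u,q)\le Cuq^{2-\alpha}. \tag{4.2}$$

The first relation is the transformed homogeneous equation for $y^{-1}\rho_u(dy)$ with kernel $y^\alpha+z^\alpha$. The second forces all mass to start at size zero.

**Lemma 4.3.** *If $\alpha\in[0,1/2]$, there is at most one admissible family.*

*Proof.* Take two admissible families, and put $H=(\sqrt{F_1}-\sqrt{F_2})^2$ and $\mathcal E(u)=\int_0^\infty Hq^{\alpha-3}dq$. By (4.2),

$$\mathcal E(u)\le\int_0^\infty\min\{1,Cuq^{1-\alpha}\}^2q^{\alpha-2}dq\le C'u \tag{4.3}$$

and

$$\partial_uH=-\tfrac12(P_1+P_2)H-\tfrac12(F_1-F_2)(P_1-P_2).$$

Let $v=(F_1-F_2)/q$ and $w=q^{\alpha-1}(P_1-P_2)$. Locally uniformly in $u$, we have $|v|\le C\min\{q^{1-\alpha},q^{-\delta}\}$ and $|w|\le1$. Fubini's theorem therefore shows that $\mathcal E$ is non-increasing, provided that

$$\int_0^\infty vw\,\frac{dq}q\ge0. \tag{4.4}$$

In that case (4.3) forces $\mathcal E=0$, which proves the lemma.

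For $\alpha=0$ we have $v=w$, so (4.4) is clear. Let $\alpha>0$. Then $q^{\alpha-1}(1-e^{-q})$ belongs to $L^1\cap L^2(dq/q)$, and hence so does $w$. The same holds for $v$ by the bound above. Recall that

$$\int_0^\infty(1-e^{-qy})q^{-1-z}dq=-\Gamma(-z)y^z\qquad\text{for }0<\operatorname{Re}z<1.$$

Let $g(\xi)$ be the difference of the integrals of $y^{i\xi}$ against the two measures at time $u$. For $\xi\ne0$ we obtain

$$\int_0^\infty vq^{-i\xi}\frac{dq}q=-\Gamma(-1-i\xi)g(\xi),\qquad\int_0^\infty wq^{-i\xi}\frac{dq}q=-\Gamma(\alpha-1-i\xi)g(\xi).$$

The first identity follows by letting $\operatorname{Re}z\uparrow1$, with dominated convergence on both sides.

By Plancherel's theorem, (4.4) holds if

$$Z(\xi):=\frac{\Gamma(\alpha-1-i\xi)}{\Gamma(-1-i\xi)}=-i\xi\,\frac{1+i\xi}{1-\alpha+i\xi}\,\frac{\Gamma(\alpha-i\xi)}{\Gamma(1-i\xi)}$$

has non-negative real part. By symmetry we may take $\xi>0$. The product formula for $\Gamma$ shows that the last quotient has argument

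$$S=\sum_{j\ge0}\Big(\arctan\frac\xi{j+\alpha}-\arctan\frac\xi{j+1}\Big).$$

This is an alternating series with decreasing terms, so $\arctan(\xi/\alpha)-\arctan\xi\le S\le\pi/2$. Since $\alpha\le1-\alpha$, we conclude that

$$\arg Z(\xi)=-\frac\pi2+S-\Big(\arctan\frac\xi{1-\alpha}-\arctan\xi\Big)\in\Big[-\frac\pi2,0\Big].$$

This proves (4.4). ∎

### 4.4 Proof of Theorem 1.5

For large $R$ and $u>0$, define $t$ by $\tau(t)=uR^{1-\alpha}$, so that $\sigma(t)=u^{1/(1-\alpha)}R$. Let $\rho_u^R=\sum_kkN_k(t)\delta_{k/R}$, and let $F^R,P^R$ be its transforms. Then $F^R(u,q)=R\,\Phi(t,q/R)$.

With $q'=q\sigma/R$, the identity in (3.3) becomes

$$-\partial_uF^R=\Big(\frac R\sigma\Big)^{2-\alpha}\int\frac{(y^\alpha+z^\alpha)(1-e^{-q'y})(1-e^{-q'z})}{2yz}\,d\Pi_t.$$

The integrand is bounded and continuous, and it does not depend on $R$. If $\Pi_t$ is replaced by $\mu_t\otimes\mu_t$, the right-hand side equals $F^RP^R$. By Lemma 4.2, $\partial_uF^R$ is locally bounded uniformly in $R$, and $\partial_uF^R+F^RP^R\to0$ in $L^1_{\rm loc}(du)$ for each $q$.

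The functions $F^R$ are also $1$-Lipschitz in $q$. Every sequence $R\to\infty$ thus has a subsequence along which $F^R$ converges locally uniformly. By tightness and the uniqueness of Laplace transforms, $\rho_u^R$ then converges weakly, for every $u$, to a weakly continuous family of probability measures $\rho_u$.

Dominated convergence gives $\partial_uF=-FP$. The second part of (4.2) follows from (3.4), and the negative moment is bounded by Proposition 1.4. Hence $\rho$ is admissible.

By Lemma 4.3, $\rho$ depends only on $\alpha$, so no subsequence is needed. Taking $u=1$ gives $\mu_t\to\mu_*:=\rho_1$. For each $b>0$, the function $bF(b^{1-\alpha}u,q/b)$ also comes from an admissible family. It therefore equals $F$, which means that $\rho$ is self-similar. For $\alpha=0$, (4.2) gives $F=q/(1+uq)$ and so $\mu_*=ye^{-y}dy$.

The second limit in (1.5) is Lemma 4.1 when $\chi\in C_c^1$. It extends to bounded continuous $\chi$ by tightness and uniform approximation. Finally, (1.6) follows from (1.5), because $y\mapsto\chi(y)G_{y^{-\beta}}$ is bounded and continuous with values in $L^1$. ∎

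## 5 Self-similar profiles on the line

### 5.1 A regularised problem

Let $\varepsilon\in(0,1/4)$ and $\Omega_\varepsilon=\mathbb R\times[\varepsilon,1/\varepsilon]$. Let $\eta$ be an even, continuous, compactly supported probability density which is positive on $[-1,1]$, and put $\eta_\varepsilon=\varepsilon^{-1}\eta(\cdot/\varepsilon)$.

Denote by $\mathcal P$ the set of probability measures on $\Omega_\varepsilon$ with $\int x^2d\nu\le D(\varepsilon)/\ell$. It is convex and weakly compact. For $\nu\in\mathcal P$ define

$$\begin{aligned}\mathcal A_\nu\psi={}&D\psi_{xx}-\ell x\psi_x-a(m-\varepsilon)\psi_m\\&+\int\eta_\varepsilon(x-x')\frac{K(m,m')}{m'}\big[\psi(x,\min\{m+m',1/\varepsilon\})-\psi(x,m)\big]\nu(dx',dm').\end{aligned}$$

This operator generates a jump diffusion on $\Omega_\varepsilon$ with bounded continuous jump rates, and $\mathcal A_\nu x^2\le2D(\varepsilon)-2\ell x^2$. If the process starts at $x=0$, the time averages of its law stay in $\mathcal P$. Each of their limit points $\nu'$ satisfies

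$$\int\mathcal A_\nu\psi\,d\nu'=0\qquad\text{for all }\psi\in C_c^2(\Omega_\varepsilon). \tag{5.1}$$

The set of $\nu'\in\mathcal P$ satisfying (5.1) is therefore non-empty. It is convex, and its graph as a function of $\nu$ is closed. The Kakutani–Fan–Glicksberg theorem gives $\nu=\nu^\varepsilon$ for which (5.1) holds with $\nu'=\nu$. By a cut-off in $x$, this identity extends to the test functions of at most linear growth used below.

If $\psi$ is non-increasing in $m$, the jump term is non-positive. Hence

$$0\le\int\big(D\psi_{xx}-\ell x\psi_x-am\psi_m\big)d\nu^\varepsilon. \tag{5.2}$$

### 5.2 Uniform estimates

**Lemma 5.1.** *Fix $p\in(\lambda,1-\beta/2)$. We have $\nu^\varepsilon=\nu_x^\varepsilon(dm)\,dx$ and, uniformly in $\varepsilon$,*

$$\int\big(m^{p-1}+m^{1-\alpha}+|x|\big)d\nu^\varepsilon\le C,\qquad\int D\,d\nu_x^\varepsilon\le C,\qquad\int m^{p-1-\beta/2}d\nu_x^\varepsilon\le C(1+|x|).$$

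*Proof.* We omit the index $\varepsilon$. Put $M=\int m^{p-1}d\nu$, and let $\kappa$ be as in Section 3, so that $a(1-p)=\kappa/2$.

*Step 1: localisation.* Let $\xi=xm^{\beta/2}$ and $W(\xi)=(1+\xi^2)^{1/2}$. The function $\psi=m^{p-1}W(\xi)$ is non-increasing in $m$. Its integrand in (5.2) is

$$m^{p-1}\Big(W''-\tfrac12\xi W'+\tfrac\kappa2W\Big)\le m^{p-1}\Big(\tfrac32-\tfrac{1-\kappa}2W\Big).$$

Consequently,

$$\int m^{p-1}W(\xi)\,d\nu\le CM. \tag{5.3}$$

The same argument with $p$ replaced by $1-\beta/2$ gives

$$\int|x|\,d\nu\le C\int m^{-\beta/2}d\nu\le C(1+M).$$

*Step 2: small sizes.* We may assume $M\ge4$, so that $R\le1$ in (3.1). Let $n_i$ be the integral of $m^{-1}$ with respect to $\nu$ over the set $\{2^i\le m<2^{i+1},\ |\xi|\le\Lambda\}$. By (5.3), the hypothesis of (3.1) holds for a large fixed $\Lambda$.

For $i\le0$, the projection of this set on the $x$-axis is covered by at most $C2^{-i\beta/2}/\varepsilon$ intervals of length $\varepsilon$. For two points in the same interval we have $\eta_\varepsilon(x-x')\ge c/\varepsilon$. Also, $m+m'\le4<1/\varepsilon$ for sizes in such a block. We test (5.1) with $m^{p-1}$ and apply the Cauchy–Schwarz inequality over the intervals. This gives

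$$\frac\kappa2M\ge c\sum_{2^i\le R}2^{i(p+\lambda)}n_i^2\ge cM^{1+1/\kappa}.$$

Thus $M\le C$, and so $\int|x|\,d\nu\le C$.

*Step 3: the bound in $x$.* Let $\varrho$ and $U$ be the $x$-marginals of $\nu$ and $D\nu$. Test functions independent of $m$ give $U''=-\ell(x\varrho)'$. Since $U$ and $x\varrho$ are finite measures, it follows that $U'=-\ell x\varrho$ and

$$\|U\|_{L^\infty}\le\ell\int|x|\,d\nu\le C.$$

As $D>0$, this also gives the representation $\nu=\nu_x\,dx$.

*Step 4: large sizes.* Distinguishing $m'\le m$ and $m'>m$, we find

$$\frac{K(m,m')}{m'}\big((m+m')^{1-\alpha}-m^{1-\alpha}\big)\le C\big(D(m)+D(m')\big).$$

The test function $m^{1-\alpha}$ therefore gives $\int(m-\varepsilon)m^{-\alpha}d\nu\le C\|U\|_{L^\infty}$. Since $\varepsilon m^{-\alpha}\le1$, we obtain $\int m^{1-\alpha}d\nu\le C$.

*Step 5: the local bound.* Take $\psi=m^{p-1}\exp(-|x-x_0|m^{\beta/2})$, which is non-increasing in $m$. It satisfies

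$$D\psi_{xx}=\psi-2m^{p-1-\beta/2}\delta_{x_0},\qquad|x\psi_x|+|m\psi_m|\le Cm^{p-1}\big(1+|x_0|m^{\beta/2}\big).$$

We average in $x_0$ against an arbitrary non-negative function in $C_c^\infty$, which makes $\psi$ admissible in (5.2). Since $m^{p-1+\beta/2}\le1+m^{p-1}$, the last estimate of the lemma follows. ∎

### 5.3 Proof of Theorem 1.7

By Lemma 5.1, a subsequence of $\nu^\varepsilon$ converges weakly to a probability measure $\nu$ on $\mathbb R\times(0,\infty)$ which satisfies the same bounds. Fix $\psi\in C_c^2$. The linear terms of (5.1) converge to those of (1.7).

For small $\varepsilon$, the cut-off at $1/\varepsilon$ has no effect on the integrand

$$B(x,m,m')=\frac{K(m,m')}{m'}\big[\psi(x,m+m')-\psi(x,m)\big].$$

This function vanishes unless $|x|\le C$, $m\le C$ and $m+m'\ge c$. It satisfies

$$|B|\le C\,D(\min\{m,m'\})\min\{1,(m')^{\alpha-1}\}.$$

By Lemma 5.1, the quadratic term is bounded uniformly in $\varepsilon$. The region $m'>1/\delta$ contributes at most $C\delta^{1-\alpha}$ to it, and the region $\min\{m,m'\}<\delta$ at most $C\delta^{1-\beta/2-p}$. Both exponents are positive, and the same estimates hold for $\nu$.

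By uniform approximation on compact sets, it thus suffices to pass to the limit for integrands $g(x)\chi_1(m)\chi_2(m')$ with smooth, compactly supported factors. Put $U_\chi^\varepsilon(x)=\int\chi\,d\nu_x^\varepsilon$. These functions are bounded uniformly in $\varepsilon$. Testing (5.1) with $g(x)\chi(m)/D(m)$ shows that

$$(U_\chi^\varepsilon)''+\ell\,(xU_{\chi/D}^\varepsilon)'$$

is a measure whose total variation on compact sets is bounded uniformly in $\varepsilon$. Hence the functions $U_\chi^\varepsilon$ are locally Lipschitz, uniformly in $\varepsilon$, and converge locally uniformly to $U_\chi=\int\chi\,d\nu_x$. It follows that

$$\int g\,U_{\chi_1}^\varepsilon\,(\eta_\varepsilon*U_{\chi_2}^\varepsilon)\,dx\longrightarrow\int g\,U_{\chi_1}U_{\chi_2}\,dx.$$

This proves (1.7). ∎
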